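\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathtools,enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Capa}{Cap}
\DeclareMathOperator{\Loop}{Loop}
\DeclareMathOperator{\med}{med}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\En}{\mathcal E}
\newcommand{\Fn}{\mathcal F}
\newcommand{\Hn}{\mathcal H}
\newcommand{\hh}{\mathfrak h}
\newcommand{\ep}{\varepsilon}
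\newcommand{\step}[1]{\smallskip\emph{Step #1.}}

\title[Conformal invariance and exact solvability]{Conformal invariance and exact solvability of a Brownian particle in a planar free field potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider a Brownian particle on the edges of the square lattice whose drift is~$\gamma$ times the gradient of the Gaussian free field. For every~$\gamma>0$, its quenched law on unparametrized curves converges to a function of the continuum field, and this limit is conformally invariant. The model is also exactly solvable: Doob transforms of the particle map free fields to free fields, with an explicit density. Consequently, on every graph, the effective resistance is distributed as an exponential functional of one Brownian bridge. In the plane this gives a Cardy-type formula, in which the domain enters only through an extremal distance.
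\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Brownian motion in a free field potential}

Let~$h$ be a Gaussian free field in a planar domain and let~$\gamma>0$. This paper concerns the diffusion
\begin{equation}\label{e.sde}
dX_t=\gamma\nabla h(X_t)\,dt+\sqrt2\,dW_t\,,
\end{equation}
whose generator is~$e^{-\gamma h}\nabla\cdot(e^{\gamma h}\nabla)$. Since~$h$ is not a function, the equation must be regularized, and the question is what survives when the regularization is removed. The renormalization group analysis of~\cite{BCGLD} predicts that the disorder strength does not flow, so that each~$\gamma$ should have its own scale-invariant limit. Biskup~\cite[Problem~16.13]{Bis} asked for a construction of this limit. Armstrong, Bou-Rabee and Kuusi~\cite{ABK} recently gave one, in every dimension, for smooth log-correlated potentials and small~$\gamma$.

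In two dimensions one hopes for more from a scale-invariant limit. It should be conformally invariant, and some of its observables should have closed forms. We prove results of both kinds, with no restriction on~$\gamma$. Our regularization restricts~\eqref{e.sde} to the edges of a fine lattice. This choice preserves a hidden symmetry of the equation, and the symmetry replaces the small parameter in our estimates.

\subsection{The model}

A \textbf{metric graph} is a finite graph in which each edge~$e$ is a segment of length~$|e|>0$. It comes with a set~$\partial$ of boundary vertices that meets every component. For~$g\in\R^\partial$, let~$\P_g$ be the law of the free field with boundary values~$g$. The values of~$h$ at the other vertices have density proportional to~$\exp(-\sum_{e=xy}(h_x-h_y)^2/2|e|)$, and they are joined along the edges by independent standard Brownian bridges. The particle is the diffusion on the graph with Dirichlet form~$\int e^{\gamma h}|u'|^2$ on~$L^2(e^{\gamma h}dx)$. Watched on the vertices, it is the random walk with conductances
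\[
c_e\coloneqq\Bigl(\int_ee^{-\gamma h}\Bigr)^{-1}\,.
\]
Its law for a fixed field is called \textbf{quenched}, and the average over the field is called \textbf{annealed}.

For a bounded domain~$D\subset\C$, let~$D_n$ be the union of the edges at those vertices of~$2^{-n}\Z^2\cap D$ whose four open edges lie in~$D$. The remaining endpoints form the boundary. Every edge is given length one, although it is drawn with length~$2^{-n}$. The field~$h_n$ on~$D_n$ with zero boundary values converges in law, as a distribution, to the free field~$h$ on~$D$, whose covariance behaves like~$\frac1{2\pi}\log\frac1{|x-y|}$. For a Jordan domain~$U\Subset D$, let~$\mathbf P^U_{n,x}$ be the quenched law of the particle started at~$x$ and stopped on leaving~$U$. We regard it as a law on curves modulo increasing reparametrization, with the uniform distance minimized over parametrizations.

\subsection{The scaling limit}

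\begin{theoremA}[Conformally invariant scaling limit]\label{t.A}
Let~$\gamma\in(0,\infty)$ and let~$D$ be a Jordan domain. There are laws~$\mathbf P_x^{U,h}$ on curves, indexed by Jordan domains~$U\Subset D$ and points~$x\in U$ and measurably determined by the free field~$h$ on~$D$, with the following properties.
\begin{enumerate}[label=(\roman*)]
\item \underline{\emph{Convergence}}: If~$x_n\in D_n$ and~$x_n\to x$, then~$(h_n,\mathbf P^U_{n,x_n})$ converges in law to~$(h,\mathbf P_x^{U,h})$. In particular, the quenched laws converge in probability under every coupling in which the fields do.
\item \underline{\emph{Conformal invariance}}: Let~$\varphi:D'\to D$ be a conformal bijection between Jordan domains. Almost surely, for all~$x\in U\Subset D'$, the map~$\varphi$ sends~$\mathbf P_x^{U,h\circ\varphi}$ to~$\mathbf P_{\varphi(x)}^{\varphi(U),h}$.
\item \underline{\emph{Dependence on the field}}: For each~$U$, the family~$(\mathbf P_x^{U,h})_{x\in U}$ is not deterministic. In particular, the limit is not a time change of Brownian motion.
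\end{enumerate}
\end{theoremA}

No logarithmic term is added to~$h\circ\varphi$ in~(ii), in contrast with Liouville quantum gravity. Since~$h\circ\varphi$ is a free field on~$D'$, the annealed law of the curve is conformally invariant as well. The theorem includes the values of~$\gamma$ at and above the critical point of Gaussian multiplicative chaos.

\subsection{Exact formulas}

On a metric graph, let~$\Lambda(f)$ be the minimum of~$\int e^{\gamma h}|u'|^2$ over functions equal to~$f$ on~$\partial$, and let~$u_f$ be the minimizer. Thus~$u_f(x)$ is the quenched mean of~$f$ at the point where the particle started at~$x$ hits~$\partial$. We can write~$\Lambda(f)=\sum_{i<j}\Lambda_{ij}(f_i-f_j)^2$ with~$\Lambda_{ij}\geq0$. A superscript~$0$ denotes the same objects for~$h\equiv0$.

\begin{theoremA}[Exact solvability]\label{t.B}
The following statements hold on every connected metric graph and for every~$\gamma\in(0,\infty)$.
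\begin{enumerate}[label=(\roman*)]
\item \underline{\emph{Doob transforms}}: For~$g\in\R^\partial$, the random variable
\[
\mathcal M_g\coloneqq\exp\biggl(\frac12\Lambda^0(g)-\frac4{\gamma^2}\sum_{i<j}\Lambda_{ij}\Bigl(\cosh\frac{\gamma(g_i-g_j)}2-1\Bigr)\biggr)
\]
has mean one under~$\P_0$. Under~$\mathcal M_g\P_0$, the vertex values of~$h+\frac2\gamma\log u_{\exp(\gamma g/2)}$ are distributed as those of the free field with boundary values~$g$.
\item \underline{\emph{Effective resistance}}: Split~$\partial$ into two nonempty sets, and let~$g$ equal~$a$ on the first and~$b$ on the second. Let~$R$ be the effective resistance between the two sets, and let~$L$ be its value for~$h\equiv0$. Under~$\P_g$,
\begin{equation}\label{e.exact}
R\overset{\mathrm{law}}=\int_0^Le^{-\gamma\mathsf b_s}\,ds\,,
\end{equation}
where~$\mathsf b$ is a standard Brownian bridge of length~$L$ from~$a$ to~$b$.
\item \underline{\emph{Annealed identities}}: For every~$f\in\R^\partial$, we have~$\E_0[\Lambda(f)]=\Lambda^0(f)$ and~$\E_0[u_f]=u_f^0$. In particular, the annealed exit distribution does not depend on~$\gamma$.
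\end{enumerate}
\end{theoremA}

Now let~$D$ be a polygon with axis-parallel sides and dyadic corners, and mark two disjoint closed boundary arcs with dyadic endpoints. Form a metric graph from all edges of~$2^{-n}\Z^2$ in~$\overline D$, with~$\partial$ the set of vertices on the two arcs. The field is zero on the arcs and free on the rest of~$\partial D$.

\begin{theoremA}[A Cardy formula for the conductance]\label{t.C}
For every~$\gamma\in(0,\infty)$, the effective conductance~$\mathsf C_n$ between the two arcs converges in law. If~$L$ is the extremal distance between the arcs in~$D$, then, for every~$\lambda\geq0$,
\[
\lim_{n\to\infty}\E\bigl[e^{-\lambda\mathsf C_n}\bigr]=\exp\biggl(-\frac2{\gamma^2L}\operatorname{arccosh}^2\Bigl(1+\frac{\gamma^2\lambda}4\Bigr)\biggr)\,.
\]
\end{theoremA}

We do not treat the time parametrization of the limit. We also do not extend Theorem~\ref{t.A} up to~$\partial D$, or identify our limit with the one obtained in~\cite{ABK} from smooth fields.

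\subsection{Overview of the proofs}

The argument has five parts.
\begin{enumerate}
\item \textbf{Exact formulas (Section~\ref{s.exact}).} A formula of Yor represents the free field as a mixture of gradient fields with interaction~$\cosh$. For these fields, we use the Schr\"odinger potential of the generator as a coordinate. Doob transforms fix this potential, and its law depends on the boundary values only through the factor~$\mathcal M_g$.

\item \textbf{Estimates on annuli (Section~\ref{s.annuli}).} We show that the conductance across an annulus and the resistance around it are tight. The first bound comes from~$\E_0\Lambda=\Lambda^0$. The second comes from the exact constant in the tail of~\eqref{e.exact}: an insulating arc would make large resistances more likely than the formula allows.

\item \textbf{Subsequential limits (Sections~\ref{s.energies} and~\ref{s.limits}).} These bounds give limits of the Dirichlet forms along subsequences. Any two limits are comparable, and each is a function of the field.

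\item \textbf{Uniqueness (Section~\ref{s.unique}).} Let~$c$ be the largest constant for which two limits satisfy~$\Fn\geq c\En$, and consider~$\En+t(\Fn-c\En)$ as~$t\to\infty$. After zooming in, the optimality of~$c$ produces a nonconstant function whose energy stays bounded. The uniform closure of the set of such functions is a vector lattice. It is deterministic by a zero--one law, and the symmetries of~$\Z^2$ then force it to contain every continuous function. This leads to~$\Fn=c\En$.

\item \textbf{Conformal invariance (Section~\ref{s.conformal}).} Uniqueness gives invariance under rotations and dilations. The same zoom extends it to conformal maps. The law of the curve is then recovered from exit distributions.
\end{enumerate}

\subsection{Comparison with previous work}

For conductances given by exponentials of the discrete free field, Biskup, Ding and Goswami~\cite{BDG} found the resistance and exit-time exponents for every~$\gamma$. Ding and Wang~\cite{DW} proved tightness for small~$\gamma$. The closest result to Theorem~\ref{t.A} is that of~\cite{ABK}. It includes the time parametrization and all dimensions, but it requires weak disorder and does not address conformal invariance.

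We borrow three devices from~\cite{ABK}: harmonic replacement on small cells, integration of a count of bad scales against an energy measure, and selection of scales at which this measure is doubling. Optimal comparison constants and the Efron--Stein proof of measurability come from the work of Gwynne and Miller~\cite{GM1,GM2} on Liouville quantum gravity metrics. The subtraction of one Dirichlet form from another is due to Barlow, Bass, Kumagai and Teplyaev~\cite{BBKT}, who used it on Sierpi\'nski carpets. The lattice argument of Section~\ref{s.unique} takes the place of their heat kernel bounds, and of the weak-disorder concentration estimate in~\cite{ABK}.

As~$\gamma\to\infty$, the identity~\eqref{e.exact} gives the law of the highest level at which the field connects the two boundary sets. This law was found by Lupu and Werner~\cite{LW}. On a single edge, the transformation in Theorem~\ref{t.B}(i) is the one studied by Matsumoto and Yor~\cite{MY}. Our change of variables is modeled on that of Sabot, Tarr\`es and Zeng~\cite{STZ} for the vertex-reinforced jump process.

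\subsection{Notation}

Squares are open and axis-parallel. A square is \textbf{dyadic} if its side is a power of two and its center has dyadic rational coordinates, and~$S_0\coloneqq(-\frac12,\frac12)^2$. We write~$\lambda S$ for the concentric dilate of~$S$, and
\[
S^i\coloneqq2^{-i}S\,,\qquad A^i(S)\coloneqq S^i\setminus\overline{S^{i+1}}\,.
\]
A \textbf{loop} in an annulus is a Jordan curve in it that separates the two complementary components. A \textbf{cutoff} for an annulus is a continuous function with values in~$[0,1]$ that equals one near the bounded complementary component and zero near the other. A \textbf{chain} is a sequence of congruent annuli~$2Q_i\setminus\overline{Q_i}$, with squares~$Q_i$ such that~$Q_{i+1}$ meets~$Q_i$ and is not contained in~$2Q_i$. Loops in consecutive annuli of a chain intersect. We write~$\med$ for the median of three numbers.

If~$h$ is a free field on~$D$ and~$V\subseteq D$, then~$h=h^V+\hh_V$, where~$h^V$ is a free field on~$V$ with zero boundary values, and~$\hh_V$ is independent of~$h^V$ and harmonic in~$V$. We use the same notation on lattices, and we use the standard Gaussian bounds and convergence of these decompositions without comment; see~\cite{Bis}.

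\section{Proof of the exact formulas}\label{s.exact}

The only external input in this section is the following result~\cite[Proposition~2]{Yor}. For a standard Brownian motion~$B$ and~$T>0$, there is a measure~$\rho_T$ on~$(0,\infty)$ such that
\begin{equation}\label{e.Yor}
\Bigl(B_T\,,\ e^{B_T}\Big/\int_0^Te^{2B_s}\,ds\Bigr)\quad\text{has law}\quad e^{-r\cosh x}\,dx\,\rho_T(dr)\,.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{t.B}]
Let~$I$ be the set of interior vertices. By subdividing, we may assume that there are no self-loops or multiple edges, and that any given point is a vertex. Set
\[
\kappa\coloneqq4/\gamma^2\,,\qquad t\coloneqq\gamma h/2\,,\qquad\psi\coloneqq e^t\,,\qquad W_{xy}\coloneqq c_{xy}/(\psi_x\psi_y)\,.
\]
Apply~\eqref{e.Yor} on each edge~$e=xy$, with~$B=t_x-t$ run for time~$|e|/\kappa$. The second variable in~\eqref{e.Yor} is then~$\kappa W_e$. Hence the law of~$(t_I,W)$ under~$\P_g$ is
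\begin{equation}\label{e.mixture}
e^{\Lambda^0(g)/2}\exp\Bigl(-\kappa\sum_{e=xy}W_e\cosh(t_x-t_y)\Bigr)\,dt_I\,\rho(dW)\,,
\end{equation}
with a measure~$\rho$ that does not depend on~$g$. The first factor comes from the Gaussian normalization.

\step1 We change variables. For~$x\in I$, let~$\beta_x\coloneqq\sum_yW_{xy}\psi_y/\psi_x$, and let~$H\coloneqq\operatorname{diag}(\beta)-W_{II}$. Then
\begin{equation}\label{e.psi}
H\psi_I=W_{I\partial}\psi_\partial\,.
\end{equation}
The matrix~$(\psi_xH_{xy}\psi_y)$ is the Dirichlet Laplacian of the conductances~$c$, so~$H$ is positive definite. Conversely, suppose that~$\beta$ makes~$H$ positive definite. Then~$H^{-1}$ has nonnegative entries, and by connectedness~\eqref{e.psi} has a unique solution, which is positive. So, for fixed~$W$ and~$g$, the map~$t_I\mapsto\beta$ is a bijection from~$\R^I$ onto~$\{H>0\}$. Its Jacobian is~$\det H$ in absolute value, because~$\partial\beta_x/\partial t_y=-\psi_x^{-1}H_{xy}\psi_y$.

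Let~$\widehat W\coloneqq W_{\partial\partial}+W_{\partial I}H^{-1}W_{I\partial}$, a symmetric matrix determined by~$(W,\beta)$. By~\eqref{e.psi},
\[
2\sum_{e=xy}W_e\cosh(t_x-t_y)=\sum_{x,y}W_{xy}\frac{\psi_y}{\psi_x}=\sum_{x\in I}\beta_x+\sum_{i,j\in\partial}\widehat W_{ij}\frac{\psi_j}{\psi_i}\,.
\]
We absorb the terms~$\beta_x$ and~$\widehat W_{ii}$ and the Jacobian into a measure~$m$, which does not depend on~$g$. By~\eqref{e.mixture}, the law of~$(W,\beta)$ under~$\P_g$ is
\begin{equation}\label{e.beta}
\exp\Bigl(\frac12\Lambda^0(g)-\kappa\sum_{i<j}\widehat W_{ij}\cosh\frac{\gamma(g_i-g_j)}2\Bigr)\,m(dW,d\beta)\,.
\end{equation}

\step2 We prove~(i). A function~$u$ on the vertices is~$c$-harmonic in~$I$ if and only if~$\psi u$ solves~\eqref{e.psi}. It follows that the current of~$u_f$ out of~$i\in\partial$ is~$\sum_j\psi_i\widehat W_{ij}\psi_j(f_i-f_j)$, and so
\begin{equation}\label{e.response}
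\Lambda_{ij}=\psi_i\psi_j\widehat W_{ij}\,.
\end{equation}
Under~$\P_0$ we have~$\Lambda_{ij}=\widehat W_{ij}$. Thus~$\mathcal M_g$ is the density of the law~\eqref{e.beta} with respect to the same law for~$g=0$. For a given~$(W,\beta)$, let~$\psi$ solve~\eqref{e.psi} with boundary values~$1$. Then~$\psi\,u_{\exp(\gamma g/2)}$ is the solution with boundary values~$e^{\gamma g/2}$. This proves~(i).

\step3 We prove~(ii). Let~$V$ be the sum of~$\widehat W_{ij}$ over~$i$ in the first set and~$j$ in the second. By~\eqref{e.response}, we have~$1/R=e^{\gamma(a+b)/2}V$. The identity~$\E_0\mathcal M_g=1$ reads
\begin{equation}\label{e.Laplace}
\E_0\Bigl[\exp\Bigl(-\kappa\Bigl(\cosh\frac{\gamma(a-b)}2-1\Bigr)V\Bigr)\Bigr]=\exp\Bigl(-\frac{(a-b)^2}{2L}\Bigr)\,.
\end{equation}
As~$a-b$ varies, this gives the whole Laplace transform of~$V$. So the law of~$V$ under~$\P_0$ depends only on~$L$. Its law under~$\P_g$ is obtained by weighting with~$\mathcal M_g$, a function of~$V$,~$L$ and~$a-b$. Therefore the law of~$R$ is the same as for a single edge of length~$L$, which is~\eqref{e.exact}.

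\step4 We prove~(iii). Write~$\mathcal M_{\ep f}=\exp(\frac12\ep^2\Lambda^0(f)-X_\ep)$. Then~$\ep^{-2}X_\ep\to\frac12\Lambda(f)$, and~$0\leq X_\ep\leq C\ep^2\Lambda(f)$ for~$\ep\leq1$. By~(i), we have~$\ep^{-2}\E_0[1-e^{-X_\ep}]\to\frac12\Lambda^0(f)$. Fatou's lemma shows that~$\Lambda(f)$ is integrable. Dominated convergence then gives~$\E_0\Lambda(f)=\Lambda^0(f)$, and also~$\|\mathcal M_{\ep f}-1\|_{L^2}=o(\ep)$. By~(i) again,
\[
\ep u_f^0(x)=\E_0\bigl[(\mathcal M_{\ep f}-1)h_x\bigr]+\E_0\Bigl[\mathcal M_{\ep f}\,\frac2\gamma\log u_{\exp(\gamma\ep f/2)}(x)\Bigr]\,.
\]
The first term is~$o(\ep)$, and the second is~$\ep\,\E_0u_f(x)+o(\ep)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.C}]
The resistance between the arcs for~$h\equiv0$ converges to~$L$, by the classical convergence of the finite difference Dirichlet principle. Under~$\P_0$ we have~$V=\mathsf C_n$. In~\eqref{e.Laplace}, choose~$a-b$ so that the coefficient of~$V$ is~$-\lambda$.
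\end{proof}

\section{Deterministic theory of energies}\label{s.energies}

In this section we introduce a class of objects that contains the lattice Dirichlet forms and their limits. We prove an oscillation estimate and a compactness lemma for this class.

\subsection{Definition and first properties}

\begin{definition}
An \textbf{energy} on an open set~$D$ assigns to each~$u\in C(D)$ a Borel measure~$\En(u,\cdot)$ on~$D$, possibly infinite, such that the following hold for every open~$O\subseteq D$.
\begin{enumerate}[label=(E\arabic*)]
\item $\En(\cdot,O)$ is a quadratic form with values in~$[0,\infty]$. It depends only on~$u|_O$ and vanishes on locally constant functions.
\item $\En(\cdot,O)$ is lower semicontinuous under locally uniform convergence.
\item $\En(u\vee v,O)+\En(u\wedge v,O)\leq\En(u,O)+\En(v,O)$.
\end{enumerate}
\end{definition}

The \textbf{lattice energy} is~$\En_n(u,O)\coloneqq\int_{O\cap D_n}e^{\gamma h_n}|u'|^2$. The product of an energy and a positive continuous weight is an energy. Where~$u$ and~$v$ have finite energy, polarization defines a signed measure~$\En(u,v;\cdot)$, which satisfies the Cauchy--Schwarz inequality.

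For an annulus~$A\Subset D$, let~$\Capa(\En,A)$ be the infimum of~$\En(\phi,A)$ over cutoffs~$\phi$. Let~$\Loop(\En,A)$ be the least~$K$ such that, for every~$u$ and every open~$O\supset\overline A$,
\[
\inf\bigl\{(\osc_\Gamma u)^2:\Gamma\text{ a loop in }A\bigr\}\leq K\,\En(u,O)\,.
\]
Bounds on these constants pass from small square annuli to an annulus of any shape. For~$\Capa$, take the maximum of finitely many cutoffs. For~$\Loop$, take a loop in the union of the loops of a closed chain.

A continuous function~$v$ is a \textbf{solution} in an open set~$U$ if it has three properties. It has locally finite energy in~$U$. It satisfies~$\En(v,\psi;U)=0$ for every~$\psi\in C_c(U)$ of finite energy. Its extrema over the closure of any open~$J\Subset U$ are attained on~$\partial J$. An open set~$U\Subset D$ is \textbf{regular} if~$\C\setminus U$ has finitely many components, none of them a point.

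For a weighted lattice energy, a regular set~$U$ and a continuous~$g$, there is a solution equal to~$g$ off~$U$. Indeed, solve the problem on the edges, and extend to the rest of~$U$ by the classical Dirichlet problem.

\begin{lemma}\label{l.basic}
Let~$\En$ be an energy.
\begin{enumerate}[label=(\roman*)]
\item If~$u$ and~$v$ have finite energy in~$O$, then their measures agree on~$O\cap\{u=v\}$. In particular, these measures have no atoms.
\item If~$\Fn$ is an energy and~$c\En\leq\Fn\leq C\En$ with~$c>0$, then~$\En+t(\Fn-c\En)$ is an energy for every~$t\geq0$. It is understood to be infinite where~$\En$ is.
\item If~$g$ has finite energy in~$O\Supset U$, and~$v$ is a solution in~$U$ equal to~$g$ off~$U$, then~$\En(g,O)=\En(v,O)+\En(v-g,O)$.
\item Suppose that~$\Loop(\En,A^2(S))<\infty$ for all dyadic~$S\Subset D$. Then functions of zero energy are locally constant, and a solution in~$U\Subset D$ is determined by its values on~$\partial U$.
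\end{enumerate}
\end{lemma}

\begin{proof}
Let~$T_\ep u\coloneqq(u-\ep)_+-(-u-\ep)_+$.

(i) By the Cauchy--Schwarz inequality, we may take~$v=0$. The two terms of~$T_\ep u$ are supported in~$\{u>0\}$ and~$\{u<0\}$. So~(E1) and~(E3) give~$\En(T_\ep u,O)\leq\En(u,O\setminus\{u=0\})$. Let~$\ep\downarrow0$ and use~(E2).

(ii) Property~(E1) is clear. By~(i), property~(E3) is an equality for functions of finite energy, so it survives subtraction. For~(E2), let~$u_m\to u$ with bounded energies. By the Banach--Saks theorem, the Ces\`aro means of a subsequence are Cauchy for the seminorm~$\En(\cdot,O)^{1/2}$. By~(E2) for~$\En$, they converge to~$u$ in this seminorm. The new form is convex and is continuous for this seminorm, which gives~(E2).

(iii) Test the equation with~$T_\ep(v-g)$. With~$Z\coloneqq\{|v-g|>\ep\}$, part~(i) gives~$\En(v,v-g;Z)=0$. Hence~$\En(g,Z)=\En(v,Z)+\En(v-g,Z)$. By~(E2), the function~$v-g$ has finite energy in~$O$. Let~$\ep\downarrow0$ and use~(i).

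(iv) Join two points by a chain of small annuli. A function of zero energy has arbitrarily small oscillation on some loop in each annulus, and these loops form a connected set. By continuity, the function has the same value at both points. If~$v$ and~$v'$ are solutions with the same boundary values, testing shows that~$T_\ep(v-v')$ has zero energy.
\end{proof}

\subsection{Decay of oscillation}

Part~(ii) of the next lemma is a form of Moser's logarithmic estimate that uses only truncations.

\begin{lemma}\label{l.osc}
Let~$v\in C(D)$ be a solution in~$U$, and let~$S\Subset D$ be a square.
\begin{enumerate}[label=(\roman*)]
\item If~$S^1\subseteq U$, then~$\En(v,S^4)\leq\Capa(\En,A^3(S))\,(\osc_{\partial S^3}v)^2$.
\item Suppose that~$S$ contains no component of~$\C\setminus U$, that~$a\geq\inf_{S^3}v$, and that~$v<a$ on~$\overline S\setminus U$. If~$\Capa(\En,A^1(S))\Loop(\En,A^2(S))\leq q$, then
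\[
\sup_{S^3}\,(v-a)_+\leq\bigl(1-\tfrac12e^{-8q}\bigr)\sup_{S^1}\,(v-a)_+\,.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let~$z=b-v$ for a constant~$b$, let~$\phi$ be a cutoff, and let~$Z_\eta\coloneqq\{z<\eta\phi\}$. If~$(\eta\phi-z)_+$ has compact support in~$U$, then testing with it gives
\begin{equation}\label{e.test}
\En(z,Z_\eta)=\eta\,\En(z,\phi;Z_\eta)\,.
\end{equation}
For~(i), work in~$S^3$ with~$b=\sup_{S^3}v$ and~$\eta>\osc_{\partial S^3}v$. Then~$S^4\subseteq Z_\eta$, and the Cauchy--Schwarz inequality gives the claim.

For~(ii), work in~$S^1$ with~$b=\sup_{S^1}v$ and a cutoff~$\phi$ for~$A^1(S)$. Let~$\mu\coloneqq b-a$ and~$z_0\coloneqq\inf_{S^3}z$. We may assume that~$z_0<\mu$. The identity~\eqref{e.test} holds for~$\eta\leq\mu$. Integrate it against~$\eta^{-3}d\eta$ over~$(\eta_0,\mu)$. With~$r\coloneqq\eta_0\vee(z/\phi)$, the result is
\[
\frac12\int(r^{-2}-\mu^{-2})_+\,d\En(z)=\int(r^{-1}-\mu^{-1})_+\,d\En(z,\phi)\,.
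\]
We have~$(r^{-1}-\mu^{-1})_+^2\leq(r^{-2}-\mu^{-2})_+$. The Cauchy--Schwarz inequality and the limit~$\eta_0\downarrow0$ therefore give
\begin{equation}\label{e.log}
\int_0^\mu\En(z,Z_\eta)\,\frac{d\eta}{\eta^3}\leq2\,\En(\phi,A^1(S))\,.
\end{equation}
By the maximum principle, every loop in~$A^2(S)$ contains a point where~$z\leq z_0$. It also contains a point where~$z\geq\mu$: either the loop meets~$\C\setminus U$, or it bounds a region in~$U$, where the minimum principle applies. So~$z\wedge\eta$ oscillates by at least~$\eta/2$ on every such loop when~$2z_0\leq\eta\leq\mu$. For these~$\eta$ we obtain~$\eta^2\leq4\Loop(\En,A^2(S))\,\En(z,Z_\eta)$. Now~\eqref{e.log} gives~$\log(\mu/2z_0)\leq8q$.
\end{proof}

\subsection{Compactness}

We write~$\En_j\to\En$ if the following two conditions hold.
\begin{itemize}
\item If~$u_j\to u$ locally uniformly and~$O$ is open, then~$\En(u,O)\leq\liminf\En_j(u_j,O)$.
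\item If~$F$ is a compact subset of an open set~$O$, then every~$u$ has a \textbf{recovery sequence}~$u_j\to u$, converging uniformly, with~$\limsup\En_j(u_j,F)\leq\En(u,O)$.
\end{itemize}
By~(E2), an energy is determined by the countable \textbf{array}
\[
Y(f,O,\ep)\coloneqq\inf\bigl\{\En(u,O):\sup\nolimits_O|u-f|<\ep\bigr\}\in[0,\infty]\,.
\]
Here~$f$ is a rational polynomial,~$O\Subset D$ is a finite union of dyadic squares, and~$\ep>0$ is rational. Random energies are understood as random arrays, on complete probability spaces.

\begin{lemma}\label{l.compact}
Suppose that the arrays of~$\En_j$ converge, and that~$\limsup\Capa(\En_j,A^3(S))<\infty$ for every dyadic~$S\Subset D$. Then~$\En_j\to\En$ for an energy~$\En$ determined by the limiting array. Moreover, the following hold.
\begin{enumerate}[label=(\roman*)]
\item If positive continuous weights~$w_j$ converge locally uniformly to~$w>0$, then~$w_j\En_j\to w\En$.
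\item If solutions~$v_j$ in~$U$ converge locally uniformly to~$v$, then~$v$ is a solution, and~$\En_j(v_j,\cdot)\to\En(v,\cdot)$ vaguely in~$U$.
\item $\limsup\Capa(\En_j,A)\leq\Capa(\En,A)$ and~$\Loop(\En,A)\leq\liminf\Loop(\En_j,A)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first glue functions. Let~$F\subset O\Subset D$, with~$F$ compact, and suppose that~$|u_j-v_j|\leq\ep_j\to0$ on~$O\setminus F$. By hypothesis, there are~$\phi_j\in C_c(O)$ with values in~$[0,1]$ and bounded energies that equal one near~$F$. Let~$\widetilde u_j$ equal~$u_j$ on~$F$, equal~$v_j$ off~$O$, and equal~$\med(v_j-\ep_j\phi_j,u_j,v_j+\ep_j\phi_j)$ in between. By Lemma~\ref{l.basic}(i), for every open~$P$ for which the right side is bounded,
\begin{equation}\label{e.glue}
\En_j(\widetilde u_j,P)\leq\En_j(u_j,P\cap O)+\En_j(v_j,P\setminus F)+o(1)\,.
\end{equation}

The construction of~$\En$ is now the standard one~\cite[Chapters~8,~11,~14 and~18]{DM}. Convergence of the arrays gives~$\Gamma$-convergence of~$\En_j(\cdot,O)$, in the uniform norm, for each set~$O$ of the array. Define~$\En(u,P)$ as the supremum of these limits over~$O\Subset P$. Properties~(E1)--(E3) pass to~$\En$. The set function~$\En(u,\cdot)$ is increasing, superadditive and inner regular, and it is subadditive by~\eqref{e.glue}. By the De Giorgi--Letta criterion, it extends to a Borel measure.

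Take a recovery sequence on a compact set whose boundary is not charged by~$\En(u,\cdot)$. By a diagonal argument, we can arrange that its energy measures converge weakly on this set. This gives the recovery sequences in~(i), and the lower bound in~(i) follows by integrating over level sets of~$w$.

For~(ii), Lemma~\ref{l.osc}(i) lets us take a vague limit point~$\nu$ of~$\En_j(v_j,\cdot)$. Let~$P\Subset U$ be open and let~$\psi\in C_c(P)$ have finite energy. Glue a recovery sequence for~$v+\psi$ to~$v_j$ near~$\partial P$. The minimality of~$v_j$ and~\eqref{e.glue} give
\[
\En(v,P)\leq\nu(P)\leq\En(v+\psi,P)\,.
\]
So~$v$ is a solution, and~$\psi=0$ identifies~$\nu$. Part~(iii) follows from recovery sequences, which we truncate in the case of cutoffs.
\end{proof}

\section{Estimates on annuli}\label{s.annuli}

In this section we derive from Theorem~\ref{t.B} the two bounds on which the rest of the paper depends.

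\begin{proposition}\label{p.annuli}
Let~$\En_n$ be the lattice energies on~$S_0$, and let~$A\Subset S_0$ be a square annulus. Then~$\Capa(\En_n,A)$ and~$\Loop(\En_n,A)$ are tight as~$n\to\infty$.
\end{proposition}

By the Markov property, changing the ambient domain multiplies the energy on a compact set by a weight with tight logarithm. We may therefore use these bounds, and prove them, in any domain that contains the closed outer square.

\begin{proof}[Proof of the bound on~$\Capa$]
We use two facts about the field on a metric graph. It has the strong Markov property~\cite[Section~3]{Lup}. Also, for~$M>0$, it can be coupled with a Poisson process of Brownian excursions from the boundary, with intensity~$M^2/2$ times the excursion measure, so that~$h_n\geq-M$ on every excursion~\cite[Section~2]{ALS}.

The excursion measure of the paths that contain a loop in a given annulus is bounded below, uniformly in large~$n$. So the annulus contains a loop on which~$h_n\geq-M$, with probability at least~$1-e^{-cM^2}$. By symmetry, the same holds for a loop on which~$h_n\leq M$. Let~$A'\Subset A$ be a concentric annulus of width~$w$, and surround the points of~$\partial A'$ by finitely many small annuli. With probability at least~$1-Ce^{-cM^2}$, every component of~$\{|h_n|>M\}$ that meets~$\partial A'$ then has diameter less than~$w/4$.

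Let~$Z$ be the union of the closures of these components and the part of the graph outside~$A'$. Condition on~$Z$ and on~$h_n|_Z$. The rest of the graph is a metric graph. On it,~$h_n$ is a field with zero boundary values plus a function bounded by~$M$.

Fix a smooth cutoff~$f$ for~$A'$ that is locally constant within distance~$w/3$ of~$\partial A'$. Extend~$f|_Z$ to the rest of the graph by minimizing the energy. On the event above, Theorem~\ref{t.B}(iii) bounds the conditional mean of this energy by~$e^{\gamma M}\Lambda^0(f)\leq Ce^{\gamma M}$. The minimizer extends to a cutoff for~$A$. Hence
\[
\P\bigl[\Capa(\En_n,A)>\lambda e^{\gamma M}\bigr]\leq C\lambda^{-1}+Ce^{-cM^2}\,.\qedhere
\]
\end{proof}

\begin{proof}[Proof of the bound on~$\Loop$]
Give the edge dual to~$e$ the conductance~$1/c_e$. The extremal length of a family~$\mathcal P$ of dual paths is
\[
\lambda(\mathcal P)\coloneqq\sup_{\rho\geq0}\frac{\bigl(\min_{\pi\in\mathcal P}\sum_{e\in\pi}\rho_e\bigr)^2}{\sum_e\rho_e^2/c_e}\,.
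\]
We use three standard facts~\cite{Duf}. First,~$1/\lambda$ is subadditive under unions of families. Second, if every union of one path from each~$\mathcal P_i$ contains a path of~$\mathcal P$, then~$\lambda(\mathcal P)^{1/2}\leq\sum_i\lambda(\mathcal P_i)^{1/2}$. Third, in any network, the extremal length of the cuts separating two sets, computed with the reciprocal conductances, is the effective conductance between these sets.

\step1 We reduce to paths between two small discs. Let~$A'\Subset A$ be a concentric annulus. For~$\rho_e=\int_e|u'|$ we have~$c_e\rho_e^2\leq\int_ee^{\gamma h_n}|u'|^2$. The third fact, applied in the dual network, therefore gives
\[
\Loop(\En_n,A)\leq1/\lambda(\text{dual paths crossing }A')\,.
\]
For~$p$ and~$q$ on the two boundary components of~$A'$, let~$\mathcal P(p,q,r)$ be the family of dual paths in~$A$ from~$B_r(p)$ to~$B_r(q)$. By compactness and the first fact, it suffices to find, for each such pair, an~$r>0$ for which~$1/\lambda(\mathcal P(p,q,r))$ is tight.

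\step2 We construct a barrier with a gap. Take a circle through~$p$ and~$q$, with center~$z_0$ and a radius~$\varrho$ so large that~$S_0\Subset\Omega\coloneqq\{\varrho/2<|z-z_0|<2\varrho\}$. We work with the field on~$\Omega_n$. Let~$R_n$ be the resistance between its inner and outer boundaries. For~$h\equiv0$, this resistance converges to~$L=(\log4)/2\pi$. The maximum of a bridge of length~$L$ from~$0$ to~$0$ exceeds~$T$ with probability~$e^{-2T^2/L}$. So~\eqref{e.exact} gives, for every fixed~$c>0$ and as~$T\to\infty$,
\begin{equation}\label{e.tail}
\limsup_{n\to\infty}\P\bigl[R_n\geq ce^{\gamma T}\bigr]\leq\exp\bigl(-(2/L-o(1))T^2\bigr)\,.
\end{equation}

The function~$f_0\coloneqq1-\bigl|\log(|z-z_0|/\varrho)\bigr|/\log2$ equals one on the circle and has Dirichlet integral~$4/L$. The measure~$-\Delta f_0$ is a positive multiple of arc length on the circle. So the Dirichlet integral strictly decreases if we subtract a small bump supported near the middle of the short arc from~$p$ to~$q$. After multiplying by a number slightly larger than one and smoothing, we obtain~$f\in C_c^\infty(\Omega)$ such that
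\begin{equation}\label{e.barrier}
f>1\text{ on the closed long arc from }p\text{ to }q\,,\qquad\int|\nabla f|^2<4/L\,.
\end{equation}
Follow the long arc by a chain of small annuli~$A_1,\dots,A_N\Subset\{f>1\}$, the first centered at~$p$ and the last at~$q$. Choose~$r$ much smaller than these annuli. Take a path of~$\mathcal P(p,q,r)$ and a dual loop in each~$A_i$. Their union contains a closed walk that winds once around~$z_0$, and hence a cut between the two boundaries. The second and third facts give
\begin{equation}\label{e.series}
R_n^{-1/2}\leq\lambda(\mathcal P(p,q,r))^{1/2}+\sum_{i=1}^N\Capa(\En_n,A_i)^{1/2}\,.
\end{equation}

\step3 Suppose that~$1/\lambda(\mathcal P(p,q,r))$ is not tight. By the bound on~$\Capa$, there are then~$\ep>0$,~$K<\infty$ and~$\delta_n\to0$ such that, along a subsequence, the event
\[
G_n\coloneqq\bigl\{\lambda(\mathcal P(p,q,r))\leq\delta_n\text{ and }\Capa(\En_n,A_i)\leq K\text{ for all }i\bigr\}
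\]
has probability at least~$\ep$. Fix~$T$. If~$h_n+Tf\in G_n$, then~\eqref{e.series} gives~$R_n^{-1/2}\leq N(Ke^{-\gamma T})^{1/2}+o(1)$ for the field~$h_n$. The Cameron--Martin norm of~$f$ on~$\Omega_n$ converges to~$\|\nabla f\|_2$. By the Cameron--Martin formula and the Neyman--Pearson lemma,
\[
\liminf_n\P[h_n+Tf\in G_n]\geq\Phi\bigl(\Phi^{-1}(\ep)-T\|\nabla f\|_2\bigr)=\exp\bigl(-(\tfrac12\|\nabla f\|_2^2+o(1))T^2\bigr)\,,
\]
where~$\Phi$ is the normal distribution function. In view of~\eqref{e.barrier}, this contradicts~\eqref{e.tail} for large~$T$.
\end{proof}

\section{Subsequential limit energies}\label{s.limits}

In this section we list the properties of the limits of the lattice energies. We then show that these properties imply comparability and measurability with respect to the field.

\subsection{Admissible energies}

Let~$\En$ be a random energy on~$D$, coupled with the free field~$h$ on~$D$. For a dyadic square~$S\Subset D$, define~$\En^S\coloneqq e^{-\gamma\hh_S}\En|_S$ and
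\[
K_S\coloneqq\max\bigl\{\Capa(\En^S,A^1(S)),\ \Loop(\En^S,A^2(S)),\ \Capa(\En^S,A^3(S))\bigr\}\,.
\]

\begin{definition}
The energy~$\En$ is \textbf{admissible} if it has the following properties.
\begin{enumerate}[label=(A\arabic*)]
\item For every dyadic~$S\Subset D$, the pair~$(h^S,\En^S)$ is independent of~$(\hh_S,\En|_{D\setminus\overline S})$.
\item For~$f\in C_c^\infty(D)$, the law of~$(h+f,e^{\gamma f}\En)$ is the law of~$(h,\En)$ weighted by~$\exp(\int\nabla f\cdot\nabla h-\frac12\int|\nabla f|^2)$.
\item There is a function~$K$ such that~$\P[K_S>K(\ep)]\leq\ep$ for all~$\ep>0$ and all dyadic~$S\Subset D$.
\item Almost surely, for every positive continuous~$w$, every regular~$U$ and every continuous~$g$, the energy~$w\En$ has a solution in~$U$ equal to~$g$ off~$U$.
\end{enumerate}
It is \textbf{symmetric} if the laws of the pairs~$(h^S,\En^S)$ are covariant under dyadic translations and under quarter-turns about dyadic points.
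\end{definition}

If~$\En$ is admissible or symmetric, then so is~$\En^S$, also after rescaling~$S$ to~$S_0$. The lattice energies have all these properties, with the lattice Cameron--Martin density in~(A2), for squares that are aligned with the lattice and have side at least a fixed multiple of the mesh. Property~(A3) is Proposition~\ref{p.annuli}.

Let~$\mathcal S_k$ be the family of squares~$S\Subset D$ of side~$\ell_k\coloneqq2^{-8k}$ centered on~$2^{-6}\ell_k\Z^2$. We call~$k$ the \textbf{level}. Let~$S_k(x)$ be the square of level~$k$ whose center is nearest to~$x$. Then~$S_{k+1}(x)\Subset(S_k(x))^5$. For~$x$ in a compact subset of~$D$, these squares are defined from some level~$k_0$ on, and we ignore smaller levels.

\begin{lemma}[Counting bad levels]\label{l.levels}
There are universal constants~$p_0>0$ and~$M<\infty$ with the following property. Suppose that one or several energies jointly satisfy~\textup{(A1)}. For each~$S\in\bigcup_k\mathcal S_k$, let~$B_S$ be an event of probability at most~$p_0$ that is determined by the restrictions of the energies~$\En^S$ to~$S\setminus\overline{S^5}$. Let~$F\subset D$ be compact. Outside an event of probability~$C_Fe^{-n}$, for every~$x\in F$, there are at most~$n/100$ levels~$k\leq n$ at which, for~$S=S_k(x)$, either~$B_S$ occurs or~$\osc_{S^1}\hh_S>M$.
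\end{lemma}

\begin{proof}
Fix~$x$ and write~$S_k=S_k(x)$ and~$\xi_k\coloneqq h^{S_k}-h^{S_{k+1}}$. The pair~$(\xi_k,B_{S_k})$ is determined by~$(h^{S_k},\En^{S_k})$. It is also determined by~$\hh_{S_{k+1}}$ and the energies outside~$\overline{S_{k+1}}$. By~(A1), these pairs are independent.

The function~$\xi_k$ is harmonic in~$S_{k+1}$, and its oscillation~$\zeta_k$ on~$\frac34S_{k+1}$ has uniformly Gaussian tails. On~$S_k$ we have~$\hh_{S_k}=\hh_{S_{k_0}}+\sum_{j<k}\xi_j$. Gradient estimates for harmonic functions give
\[
\sum_{k\leq n}\osc_{(S_k)^1}\hh_{S_k}\leq C\osc_{\frac34S_{k_0}}\hh_{S_{k_0}}+C\sum_{k\leq n}\zeta_k\,.
\]
So the conclusion fails at~$x$ with probability at most~$2^np_0^{n/200}+C_FC^ne^{-Mn/C}$. There are at most~$C_F2^{16n}$ different sequences~$(S_k(x))_{k\leq n}$. Take~$p_0$ small and~$M$ large.
\end{proof}

The proof also applies on lattices, at the levels above the mesh. We call~$S$ \textbf{good} if~$K_S\leq K(p_0)$ and~$\osc_{S^1}\hh_S\leq M$. On a good square, Lemma~\ref{l.osc}(ii) applies to~$\En$ with~$q=K(p_0)^2e^{\gamma M}$.

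\begin{proposition}[Compactness]\label{p.compact}
Let~$(h_j,\En_j)$ be lattice pairs on~$D$ with mesh tending to zero, or admissible pairs with a common function~$K$. Along a subsequence there is a coupling in which, almost surely, the following hold.
\begin{enumerate}[label=(\roman*)]
\item $h_j\to h$ and~$\En_j\to\En$, where~$\En$ is admissible. It is symmetric if the~$\En_j$ are.
\item For each dyadic~$S$, the constants~$K_S$ are eventually bounded. For every compact~$F$ and every~$m$, there is~$N$ such that, for all large~$j$, each~$x\in F$ has at least~$m$ good squares~$S_k(x)$ with~$m\leq k\leq N$.
\item For all~$w$,~$U$ and~$g$ as in~\textup{(A4)}, the solutions for~$w\En_j$ converge uniformly to the solution for~$w\En$.
\end{enumerate}
Countably many further sequences of energies, each bounded above and below by fixed multiples of~$\En_j$, can be made to converge simultaneously. Their limits inherit~\textup{(A1)},~\textup{(A2)} and symmetry.
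\end{proposition}

\begin{proof}
For each~$j$, record the field, the functions~$\hh_S$, the constants~$K_S$, and the least integers~$N$ in~(ii) for an exhausting sequence of sets~$F$. Record also the arrays of~$\En_j$, of each~$\En_j^S$, and of~$e^{\gamma f}\En_j$ for a countable dense set of~$f$. Do the same for the further sequences. These variables are tight, by~(A3) and Lemma~\ref{l.levels}. By the theorems of Prokhorov and Skorokhod, we may assume that they converge almost surely. This gives~(ii).

Lemma~\ref{l.compact} gives the limit~$\En$ and identifies the limits of the weighted energies. Independence and identities in law are preserved by convergence in law, and the densities in~(A2) are uniformly integrable. So~(A1),~(A2) and symmetry pass to the limit.

Let~$v_j$ be the solutions in~(iii), and let~$x\in\overline U$. Apply Lemma~\ref{l.osc}(ii) to~$\pm v_j$ on the good squares around~$x$. Take~$a=\pm v_j(x)$ if~$x\in U$, and~$a=\pm g(x)+\ep$ if~$x\in\partial U$. By~(ii), the sequence~$v_j$ is equicontinuous at~$x$. Every limit point is a solution by Lemma~\ref{l.compact}(ii). It is unique by Lemmas~\ref{l.compact}(iii) and~\ref{l.basic}(iv). This proves~(iii) and~(A4).

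Finally, apply~(iii) in an annulus~$A$ with boundary values~$0$ and~$1$, and truncate the limit slightly. By Lemma~\ref{l.basic}(iii), we get~$\Capa(\En^S,A)\leq\liminf\Capa(\En_j^S,A)$. With Lemma~\ref{l.compact}(iii), this gives~(A3).
\end{proof}

\subsection{Comparison and measurability}

\begin{proposition}[Comparison]\label{p.compare}
Let~$\En$ and~$\Fn$ be coupled in any way with the same field. Suppose that each satisfies~\textup{(A1)} and that~$\En$ satisfies~\textup{(A3)}. Suppose also that, for a set of levels~$k$ of upper density greater than~$1/4$,
\[
\P\bigl[\Capa(\Fn^S,A^3(S))>K'\bigr]\leq p_0\qquad\text{for every }S\in\mathcal S_k\,.
\]
Then~$\Fn\leq CK'\En$ almost surely, where~$C$ depends only on~$\gamma$ and~$K(p_0)$.
\end{proposition}

In particular, two energies that satisfy~(A1) and~(A3) bound each other with deterministic constants.

\begin{proof}
We work on the event where the conclusion of Lemma~\ref{l.levels} holds, for both energies, for every compact set and all large~$n$. Fix~$u$ and open sets~$O'\Subset O\Subset D$ with~$\En(u,O)<\infty$. Let~$\nu$ be the restriction to~$O$ of~$\En(u,\cdot)+\ep\,dx$.

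\step1 We choose a cover. For~$x\in\overline{O'}$ we have~$\nu(S_{n+1}(x))\geq\ep\ell_{n+1}^2$. So, with a universal constant~$C_0$ and for large~$n$, the inequality~$\nu(S_k(x))\leq C_0\nu(S_{k+1}(x))$ fails at no more than~$n/100$ levels~$k\leq n$. Hence, for infinitely many~$n$, every~$x\in\overline{O'}$ has a level~$k(x)\in[n/100,n]$ at which this inequality holds and the square~$S=S_{k(x)}(x)$ is good for~$\En$ and satisfies~$\Capa(\Fn^S,A^3(S))\leq K'$.

Select points~$x_1,x_2,\dots$ successively, and write~$Q_i\coloneqq S_{k(x_i)}(x_i)$. At each stage, take a point of~$\overline{O'}$ outside the previous squares~$Q_i^4$ with the smallest value of~$k(x)$. The process ends with a finite cover of~$\overline{O'}$ by the~$Q_i^4$. The squares~$S_{k(x_i)+1}(x_i)$ are disjoint, so~$\sum_i\nu(Q_i)\leq C_0\nu(O)$.

Choose a loop~$\Gamma_i$ in~$A^2(Q_i)$ and a cutoff~$\phi_i$ for~$A^3(Q_i)$, both nearly optimal. The factors~$e^{\pm\gamma\hh_{Q_i}}$ in the two bounds cancel up to~$e^{\gamma M}$, so
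\begin{equation}\label{e.cell}
(\osc_{\Gamma_i}u)^2\,\Fn(\phi_i,Q_i)\leq CK'\nu(Q_i)\,.
\end{equation}

\step2 We modify~$u$. For~$i=1,2,\dots$ in turn, truncate the current function inside~$\Gamma_i$ to its range on~$\Gamma_i$. This operation does not increase the oscillation on any connected set. It does not enlarge the range on a connected set unless that set lies inside~$\Gamma_i$. The final function~$\widetilde u$ therefore satisfies~$\osc_{Q_i^3}\widetilde u\leq\osc_{\Gamma_i}u$. Also,~$\widetilde u(x)$ lies in the range of~$u$ on any disc about~$x$ that is larger than all the~$Q_i$. So~$\widetilde u\to u$ uniformly as~$n\to\infty$.

Let~$m_i$ and~$M_i$ be the infimum and supremum of~$\widetilde u$ on~$Q_i^3$. On~$O'$, define
\[
v(x)\coloneqq\max\bigl\{m_i+(M_i-m_i)\phi_i(x):x\in Q_i^3\bigr\}\,.
\]
Suppose that~$x\in Q_j^4\cap\partial Q_i^3$. Near~$x$, the term with index~$i$ equals~$m_i\leq\widetilde u(x)\leq M_j$, so it does not affect the maximum. Thus~$v$ is continuous, and it is locally a maximum of finitely many of the displayed functions. By~(E3) and~\eqref{e.cell}, we have~$\Fn(v,O')\leq CK'\nu(O)$. Also,~$v\to u$ uniformly on~$O'$ as~$n\to\infty$. Use~(E2), and then let~$\ep\downarrow0$ and~$O'\uparrow O$.
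\end{proof}

\begin{proposition}[Measurability]\label{p.measurable}
An energy that satisfies~\textup{(A1)} and~\textup{(A3)} is almost surely a function of~$h$.
\end{proposition}

\begin{proof}
Fix an entry~$Y=Y(f,O,\ep)$ of the array, and let~$y\coloneqq Y/(1+Y)\in[0,1]$. The constraint defining~$Y$ is convex. If~$Y<\infty$, the parallelogram law shows that a minimizing sequence is Cauchy in energy. Its energy measures on~$O$ then converge in total variation to a measure without atoms. Let~$\nu$ be this measure divided by~$1+Y$, and let~$\nu\coloneqq0$ if~$Y=\infty$.

Cover~$\overline O$ by a fine grid, with open dyadic squares~$Q_1,\dots,Q_N$ and set of lines~$\Sigma$. By~(A1), the restrictions~$\En|_{Q_i}$ are independent given~$h$. Write~$\En$ as a function of~$h$, of these restrictions, and of one more independent variable. Resampling one of these~$N+1$ variables, given~$h$, produces an energy that differs from~$\En$ on~$O$ only in~$\Sigma$ and in at most one square. By Proposition~\ref{p.compare}, the new energy is at most~$C\En$. So~$y$ increases by at most~$C$ times the~$\nu$-mass of the set where they differ. The Efron--Stein inequality gives
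\[
\E\bigl[\operatorname{var}(y\mid h)\bigr]\leq C\,\E\Bigl[\max_i\nu(Q_i)+(N+1)\nu(\Sigma)\Bigr]\,.
\]
Among any~$m$ distinct diagonal shifts of the grid, one has~$\E\nu(\Sigma)\leq2/m$. So the last term can be made arbitrarily small at a fixed mesh. The first term tends to zero with the mesh, since~$\nu$ has no atoms.
\end{proof}

For an admissible energy, property~(A2) now says that adding~$f$ to the field almost surely multiplies the energy by~$e^{\gamma f}$. Also,~$\En^S$ is a function of~$h^S$. Hence~(A1) and symmetry hold jointly for any family of admissible energies that have them separately.

\section{Uniqueness of the limit energy}\label{s.unique}

In this section we prove that the properties above characterize the limit up to a constant.

\begin{theorem}[Uniqueness]\label{t.unique}
Two symmetric admissible energies on~$D$, built from the same field, are almost surely proportional, with a deterministic constant.
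\end{theorem}

Let~$\En$ and~$\Fn$ be admissible; symmetry is not needed in the next two lemmas. By Proposition~\ref{p.compare}, there is a largest constant~$c>0$ such that~$\Fn\geq c\En$ almost surely. For~$t\in\N$, let
\[
\Hn_t\coloneqq\En+t(\Fn-c\En)\,.
\]
By Lemma~\ref{l.basic}(ii), these are energies. They increase with~$t$, and each is comparable to~$\En$. Set~$T\coloneqq2^{14}K(p_0)e^{2\gamma M}$ and~$A_S\coloneqq S^1\setminus\overline{S^4}$. Let~$B_S(t)$ be the event that there exist a harmonic function~$f$ on~$S^1$ with~$|f|\leq M$, and a solution~$v$ for~$e^{\gamma f}\En^S$ in~$A_S$, such that
\[
\osc_{\partial S^3}v=1\qquad\text{and}\qquad\Hn_t^S(v,A_S)\leq T\,.
\]

\begin{lemma}\label{l.contact}
For each~$t$, the set of levels~$k$ such that~$\P[B_S(t)]\leq p_0$ for every~$S\in\mathcal S_k$ has upper density at most~$1/4$.
\end{lemma}

\begin{proof}
Suppose not. We show that~$\Hn_t\geq2\En$, which contradicts the maximality of~$c$. Fix~$u$ with finite energy in an open set~$O\Subset D$, and a compact set~$F\subset O$. For~$S\in\mathcal S_k$ meeting~$F$, let~$v_S$ be the solution for~$\En$ in~$S^1$ with boundary values~$u$.

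The family~$\mathcal S_k$ splits into~$2^{12}$ families of disjoint squares. Replace~$u$ by~$v_S$ on the squares of one family. The resulting function converges uniformly to~$u$ as~$k\to\infty$, by the maximum principle. So~(E2) and Lemma~\ref{l.basic}(iii) give
\begin{equation}\label{e.replace}
\sum_{S}\En(u-v_S,S)\longrightarrow0\qquad\text{as }k\to\infty\,.
\end{equation}
The same holds for~$\Hn_t$, which is comparable to~$\En$.

Suppose that~$S$ is good and that~$B_S(t)$ fails. Let~$m$ be the value of~$\hh_S$ at the center of~$S$, and take~$f=\hh_S-m$. Lemma~\ref{l.osc}(i) gives
\begin{equation}\label{e.gain}
\En(v_S,S^4)\leq K(p_0)e^{\gamma(m+M)}(\osc_{\partial S^3}v_S)^2\leq K(p_0)e^{2\gamma M}T^{-1}\Hn_t(v_S,S)\,.
\end{equation}
Integrate the count in Lemma~\ref{l.levels} against~$\En(u,\cdot)|_F$. We find arbitrarily large levels~$k$ at which the squares~$S^4$, for the squares~$S\in\mathcal S_k$ of this kind, carry at least half of~$\En(u,F)$. Sum~\eqref{e.gain} over these squares and use~\eqref{e.replace}. This gives~$\frac12\En(u,F)\leq\frac14\Hn_t(u,O)$.
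\end{proof}

Now let~$Q_j$ be dyadic squares with~$\P[B_{Q_j}(j)]>p_0$. Rescale~$h^{Q_j}$,~$\En^{Q_j}$,~$\Fn^{Q_j}$ and all the~$\Hn_t^{Q_j}$ to~$S_0$. By Proposition~\ref{p.compact}, they converge along a subsequence. We call the limit~$(h^*,\En^*,\Fn^*,(\Hn_t^*)_t)$ a \textbf{blow-up}. We do not claim that~$\Hn^*_t$ is a linear combination of~$\En^*$ and~$\Fn^*$.

\begin{lemma}\label{l.blowup}
In a blow-up, with probability at least~$p_0$, there is a nonconstant continuous function~$v$ on~$A_{S_0}$ such that
\[
\sup_t\Hn_t^*(v,A_{S_0})\leq T\qquad\text{and}\qquad\Fn^*(v,A_{S_0})\leq c\,\En^*(v,A_{S_0})\,.
\]
\end{lemma}

\begin{proof}
With probability at least~$p_0$, the rescaled events~$B_{Q_j}(j)$ occur for infinitely many~$j$. Let~$f_j$ and~$v_j$ be the corresponding functions, normalized so that~$v_j$ vanishes at a fixed point. Write~$\En_j$ and~$\Fn_j$ for the rescaled energies. Along a subsequence, the harmonic functions~$f_j$ converge locally uniformly.

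We have~$\En_j(v_j,A_{S_0})\leq T$. The bounds on~$\Loop$ in Proposition~\ref{p.compact}(ii), together with the maximum principle, show that the~$v_j$ are locally bounded. They are equicontinuous by the same statement and Lemma~\ref{l.osc}(ii). Let~$v$ be a locally uniform limit point. Its oscillation on~$\partial S_0^3$ is one.

The first bound follows from the monotonicity of~$\Hn_t$ in~$t$. For the second, note that the measure~$\Fn_j(v_j,\cdot)-c\,\En_j(v_j,\cdot)$ has mass at most~$T/j$. Moreover,~$\En_j(v_j,\cdot)\to\En^*(v,\cdot)$ vaguely, by Lemma~\ref{l.compact}(i) and~(ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.unique}]
Assume now that~$\En$ and~$\Fn$ are symmetric.

\step1 We show that in every blow-up, almost surely,
\begin{equation}\label{e.finitecap}
\sup_t\Capa(\Hn_t^*,A^3(S_0))<\infty\,.
\end{equation}
For a dyadic square~$S$ with~$2S\Subset S_0$, let~$\mathcal N(S)$ be the closure in~$C(\overline S)$ of the set of functions~$u$ with~$\sup_t\Hn_t^*(u,S)<\infty$. By~(E1) and~(E3), this is a closed vector lattice that contains the constants.

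By Proposition~\ref{p.measurable}, each~$\Hn_t^*$ is a function of~$h^*$. By~(A2), adding a function of~$C_c^\infty(S_0)$ to~$h^*$ multiplies all the~$\Hn^*_t$ by one bounded weight, so it leaves~$\mathcal N(S)$ unchanged. A function of a Gaussian field that is invariant under a dense space of Cameron--Martin shifts is almost surely constant~\cite[Theorem~2.5.2]{Bog}. Apply this to the distances from~$\mathcal N(S)$ to a countable dense subset of~$C(\overline S)$. It follows that~$\mathcal N(S)$ is deterministic. By symmetry, the spaces~$\mathcal N(S)$ are then carried to each other by dyadic translations and quarter-turns.

By Lemma~\ref{l.blowup}, some~$\mathcal N(S)$ contains a function~$v$ that is not constant on~$S^2$. The space~$\mathcal N(S^1)$ contains all small translates of~$v$. So it contains a smooth mollification~$\bar v$ with~$\nabla\bar v(x_0)\neq0$ at some dyadic point~$x_0$. On a small dyadic square~$Q$ centered at~$x_0$, the function~$\bar v$ and its quarter-turn about~$x_0$ separate points. By the lattice form of the Stone--Weierstrass theorem,~$\mathcal N(Q)=C(\overline Q)$.

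Approximate a bump function and truncate. We obtain~$\phi\in C_c(Q)$ with values in~$[0,1]$, equal to one on~$Q^1$, such that~$\sup_t\Hn_t^*(\phi,Q)<\infty$. The same holds for the dyadic translates of~$Q$. A maximum of finitely many of these functions is a cutoff for~$A^3(S_0)$. This proves~\eqref{e.finitecap}.

\step2 We return to the original energies. For~$S\in\mathcal S_k$, let~$a_k(t)$ be the least number such that
\[
\P\bigl[\Capa(\Hn_t^S,A^3(S))>a_k(t)\bigr]\leq p_0\,.
\]
Let~$b_k(t)$ be one if~$\P[B_S(t)]>p_0$, and zero otherwise. By symmetry, neither number depends on the choice of~$S$. Regard~$(a_k,b_k)$ as a point of the compact space~$([0,\infty]\times\{0,1\})^\N$. Let~$\Pi$ be a limit point of the empirical measures of these points over~$k\leq n$.

Since~$b_k(t)$ is nonincreasing in~$t$, Lemma~\ref{l.contact} gives~$\Pi[b\equiv1]\geq3/4$. Consider a point~$(a,b)$ of the support of~$\Pi$ with~$b\equiv1$. It is the limit of~$(a_{k_j},b_{k_j})$ for a sequence of levels with~$b_{k_j}(j)=1$. These levels define a blow-up. By~\eqref{e.finitecap} and Lemma~\ref{l.compact}(iii), we obtain~$\sup_ta(t)<\infty$.

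We can therefore choose~$K'<\infty$ with~$\Pi[\sup_ta(t)<K']>1/2$. For every~$t$, the levels with~$a_k(t)<K'$ then have upper density at least~$1/2$. Proposition~\ref{p.compare} gives~$\Hn_t\leq CK'\En$, with a constant that does not depend on~$t$. Letting~$t\to\infty$ yields~$\Fn=c\En$.
\end{proof}

\section{Conformal invariance and convergence of the paths}\label{s.conformal}

In this section we prove that the limit energy is conformally invariant, and we deduce Theorem~\ref{t.A}.

\subsection{Conformal invariance of the energy}

Let~$\En$ be a symmetric admissible energy on a Jordan domain~$D$. For a Jordan domain~$V\subseteq D$, let~$\En^V\coloneqq e^{-\gamma\hh_V}\En|_V$. On each dyadic square~$S\Subset V$,
\begin{equation}\label{e.local}
\En^V=e^{\gamma(h^V-h^S)}\En^S\,.
\end{equation}
Hence~$\En^V$ is a function of~$h^V$, and this function is covariant under dyadic translations and quarter-turns. Likewise, the restriction of~$\En$ to~$D\setminus\overline V$ is a function of~$\hh_V$.

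For a conformal bijection~$\varphi:D'\to V$, define
\[
\En_\varphi(u,O)\coloneqq\En^V(u\circ\varphi^{-1},\varphi(O))\,.
\]
We regard~$\En_\varphi$ as a function of the free field~$h^V\circ\varphi$ on~$D'$. This lets us compare the energies of different maps on the same field.

Each~$\En_\varphi$ is admissible, with a function~$K$ that does not depend on~$\varphi$. Property~(A1) follows from the remarks after~\eqref{e.local}, and~(A2) and~(A4) are immediate. For~(A3), Koebe's distortion theorem lets us treat each annulus~$\varphi(A^i(S))$ with a bounded number of dyadic squares. Their sides and their distances to~$\partial\varphi(S)$ are comparable to the conformal radius of~$\varphi(S)$ seen from their centers. On these squares, the weights in~\eqref{e.local} have uniformly tight logarithms.

\begin{theorem}[Conformal invariance of the energy]\label{t.conformal}
For every conformal bijection~$\varphi:D'\to D$ between Jordan domains, the admissible energy~$\En_\varphi$ is symmetric. Consequently, it is proportional to every symmetric admissible energy on~$D'$.
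\end{theorem}

\begin{proof}
A \textbf{chart} is a conformal embedding of a neighborhood of~$\overline{S_0}$ into~$D$. It suffices to prove that the energy~$\En_\chi$ on~$S_0$ is the same for all charts~$\chi$. The second assertion then follows from Theorem~\ref{t.unique}.

\step1 We treat the charts~$\chi(z)=\lambda z+b$ with~$\lambda,b\in\Z[i,\frac12]$. These maps carry dyadic translations and quarter-turns to maps of the same kind, so~$\En_\chi$ is symmetric. Let~$\En_\circ$ be one of these energies. By Theorem~\ref{t.unique}, we have~$\En_\chi=c(\chi)\En_\circ$. By Proposition~\ref{p.compare}, the constants~$c(\chi)$ are bounded above and away from zero.

Let~$\psi$ be a map of the same form with~$\psi(S_0)\Subset S_0$. Since~$\En_{\chi\circ\psi}=(\En_\chi)_\psi$, the ratio~$\theta=c(\chi\circ\psi)/c(\chi)$ does not depend on~$\chi$. Iterating~$\psi$ shows that the powers of~$\theta$ stay bounded above and away from zero. So~$\theta=1$.

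Now take two such charts~$\chi$ and~$\chi'$, with multipliers~$\lambda$ and~$\lambda'$. For large~$m$, compose them with~$z\mapsto2^{-m}\lambda'z$ and~$z\mapsto2^{-m}\lambda z$, respectively. The results differ by a dyadic translation. Hence~$c(\chi)=c(\chi')$, and so~$\En_\chi=\En_\circ$.

\step2 We record a continuity property. Suppose that charts~$\chi_j$ converge to a chart~$\chi$, uniformly near~$\overline{S_0}$, and pull back a single realization of~$(h,\En)$. The pullbacks of~$\En$ converge in the sense of Section~\ref{s.energies}, by~(E2) and composition with~$\chi^{-1}\circ\chi_j$. The pulled-back fields and their harmonic parts in~$S_0$ converge in probability. So, along a subsequence, the pairs formed by~$\En_{\chi_j}$ and its field converge almost surely to the pair formed by~$\En_\chi$ and its field. Every limit of the former pairs in Proposition~\ref{p.compact} therefore has the law of the latter pair.

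By density,~$\En_\chi=\En_\circ$ for all affine charts. Together with~\eqref{e.local}, this shows that~$\En_{\alpha\circ\chi}=\En_\chi$ whenever~$\alpha$ is complex affine and both~$\chi$ and~$\alpha\circ\chi$ are charts.

\step3 Let~$\chi$ be any chart. Apply Section~\ref{s.unique} on~$S_0$ to the pair~$(\En_\circ,\En_\chi)$, and let~$c$ be the largest constant with~$\En_\chi\geq c\En_\circ$. By Lemma~\ref{l.contact}, there are dyadic squares~$Q_j$ with sides tending to zero and~$\P[B_{Q_j}(j)]>p_0$. Let~$\psi_j$ be the dilation and translation that maps~$S_0$ onto~$Q_j$. The two rescaled energies are~$\En_\circ$ and~$\En_{\chi\circ\psi_j}$.

There are complex affine maps~$\alpha_j$ such that~$\alpha_j\circ\chi\circ\psi_j$ converges to an affine chart. By Step~2, the blow-up satisfies~$\Fn^*=\En^*$. The function~$v$ of Lemma~\ref{l.blowup} has finite energy, and this energy is positive by Lemma~\ref{l.basic}(iv). Therefore~$c\geq1$. Interchanging the two energies gives~$\En_\chi=\En_\circ$.
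\end{proof}

\subsection{Convergence of the path laws}

\begin{proof}[Proof of Theorem~\ref{t.A}]
By Proposition~\ref{p.compact}, every subsequence of the lattice energies on~$D$ has a further subsequence that converges almost surely, in a suitable coupling, to a symmetric admissible energy~$\En$. Fix a realization. For a regular set~$V$ and a continuous~$g$, let~$H^Vg$ be the solution for~$\En$ in~$V$ that equals~$g$ off~$V$. The corresponding lattice functions~$H_n^Vg$ converge to it uniformly. On the edges,~$H_n^Vg(y)$ is the quenched mean of~$g$ at the exit from~$V$ of the particle started at~$y$.

\step1 We approximate the curve by a Markov chain. An \textbf{$\ep$-scheme} consists of finitely many Jordan domains~$V_i\Subset D$ of diameter at most~$\ep$, and nonnegative functions~$\eta_i\in C_c(V_i)$ whose sum is one on~$\overline U$. From the current position~$y$, choose~$i$ with probability~$\eta_i(y)$, and run the particle until it leaves~$V_i\cap U$. The successive positions form a Markov chain that is absorbed on~$\partial U$. The polygon through them is within distance~$\ep$ of the stopped curve.

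The transition operator of the chain is~$g\mapsto\sum_i\eta_iH_n^{V_i\cap U}g$. It converges uniformly for each continuous~$g$. Hence the first~$m$ steps converge in law, for every~$m$, to those of a chain defined by the operators~$H^V$.

\step2 We bound the number of steps. Take a scheme of congruent squares, with~$\eta_i$ supported in~$\frac12V_i$. Let~$g_i$ take values in~$[0,1]$ and, on~$\partial V_i$, be nonzero and supported in the right side. By Lemma~\ref{l.osc}(ii), applied to~$-H^{V_i}g_i$ on good squares, the zero set of~$H^{V_i}g_i$ in~$V_i$ is open. So this function is positive in~$V_i$.

It follows that, for large~$n$, each step has a probability bounded below of either being absorbed or moving a fixed distance to the right. The number of steps is therefore tight, and the laws of the polygons converge. Since~$\ep$ is arbitrary, the laws~$\mathbf P^U_{n,x_n}$ are Cauchy in the Prokhorov metric. They converge to a law~$\mathbf P_x^U$.

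In an arbitrary scheme, each step before absorption moves the particle by a distance that is bounded below. The laws of the curves are now known to be tight, so the number of steps is tight for every scheme. Thus~$\mathbf P_x^U$ is within Prokhorov distance~$\ep$ of the law of the limiting polygon, for every~$\ep$-scheme. This determines~$\mathbf P_x^U$ from the operators~$H^V$.

\step3 We prove~(i) and~(ii). The operators~$H^V$ do not change when~$\En$ is multiplied by a constant. By Proposition~\ref{p.measurable} and Theorem~\ref{t.unique}, they are functions of~$h$ that do not depend on the subsequence. The same is then true of~$\mathbf P_x^U$, which proves~(i).

By Theorem~\ref{t.conformal}, the map~$\varphi$ carries the operators of~$h\circ\varphi$ on~$D'$ to those of~$h$ on~$D$. It also carries~$\ep$-schemes for~$U$ to~$C\ep$-schemes for~$\varphi(U)$. The characterization in Step~2 gives~(ii).

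\step4 We prove~(iii). Suppose that the family is deterministic. Then~$v\coloneqq H^U(\operatorname{Re}z)$ is a deterministic function. By~(A2), almost surely~$v$ is a solution for~$e^{\gamma f}\En$ for all~$f$ in a countable dense subset of~$C_c^\infty(D)$. Hence the measure~$\En(v,\psi;\cdot)$ vanishes for every~$\psi\in C_c(U)$ of finite energy.

Take~$\psi=\med(-C\phi,v,C\phi)$, where~$C\geq\sup_U|v|$ and~$\phi\in C_c(U)$ is a cutoff. Then~$\psi=v$ where~$\phi=1$. So~$v$ has zero energy in~$U$, and it is constant by Lemma~\ref{l.basic}(iv). This contradicts its boundary values.
\end{proof}

\end{document}
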